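\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathcal G}
\newcommand{\de}{\,\mathrm d}
\newcommand{\dd}{\mathrm d}
\newcommand{\eqdef}{\vcentcolon=}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{On the finiteness of topological types and energies of shrinkers for the motion by curvature of networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

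\begin{abstract}
\noindent We prove the conjecture that self-similarly shrinking planar networks have a universally bounded number of regions. We also show that all their junctions lie in one fixed ball and that their Gaussian energy takes only finitely many values. The last two results rest on a \L ojasiewicz gradient inequality for the Gaussian energy, an idea used in \cite{PP} to study uniqueness of blowups.
\end{abstract}

\section{Introduction}

A planar network is, informally, a connected union of finitely many curves that meet only at their endpoints, see Definition~\ref{def:Network}. It is called regular if the curves meet in threes at angles of $\frac23\pi$. Under the motion by curvature each curve moves with normal velocity equal to its curvature and the angles are preserved. We refer to \cite{BR,MNT,MNPS,INS} for the theory of this flow.

Singularities of the flow are modeled on \emph{shrinkers}, the networks that evolve by contracting homothetically. They solve $\boldsymbol k+p^\perp=0$, where $p$ is the position vector, and they are the critical points of the \emph{Gaussian energy}
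\[
\G(\Gamma)\eqdef\int_\Gamma e^{-|p|^2/2}\de s .
\]
Pluda and Pozzetta \cite{PP} proved a \L ojasiewicz--Simon inequality for $\G$ at compact regular shrinkers. In the spirit of \cite{Simon,Schulze}, they deduced that such a shrinker is the only blowup at any point where it arises as one.

A different question is which shrinkers exist. Without junctions there are only the lines through the origin and the unit circle \cite{AL}. Regular shrinkers with one bounded region were studied in \cite{CG,Lens}, those with two junctions were classified in \cite{BHM1,BHM2}, and those with two bounded regions in \cite{CL}. Stability is investigated in \cite{Chang}. Further examples with more regions are known numerically, see \cite{Hat,MNPS}. It has been conjectured that the number of bounded regions of a regular shrinker is bounded by a universal constant, see \cite{Hat} and the discussion of the classification problem in \cite{BHM1,MNPS}. As far as we know, no general bound was available for the number of regions, for their diameter, or for the energy.

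Here we prove the conjecture and bound the other two quantities as well. Besides triple junctions, we allow the junctions of order four and six that appear when an edge or a hexagonal region of a regular network collapses. The terminology is fixed in Definitions~\ref{def:Network} and~\ref{def:Shrinker}.

\begin{teo}\label{thm:Main}
There exist $N\in\N$, $R>0$ and a finite set $\mathcal E\subset(0,+\infty)$ such that every shrinker $\Gamma$, and in particular every regular shrinker, has the following properties.
\begin{enumerate}
\item $\Gamma$ has at most $N$ edges, $N$ junctions and $N$ regions. Hence shrinkers have finitely many topological types.
\item Outside the ball $B_R$, the network $\Gamma$ consists only of radial half-lines.
\item $\G(\Gamma)\in\mathcal E$.
\end{enumerate}
\end{teo}

We do not assume compactness, symmetry or an energy bound. This is in contrast with shrinking surfaces in $\R^3$, whose genus can be arbitrarily large \cite{KKM} and whose compactness theorem \cite{CM} assumes bounds on genus and area. The Gaussian density of a flow at a singular point is $(2\pi)^{-1/2}$ times the energy of a blowup \cite{MNPS}. Therefore, at points with a nondegenerate blowup, the density lies in a finite set that does not depend on the flow. The theorem concerns networks of multiplicity one, and our proof does not compute $N$ and $R$. It does not exclude continuous families of noncongruent shrinkers with the same energy.

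The first item is proved by a geometric argument. A counting identity bounds the number of all regions by the number of those that reach the unit disk. Since areas are bounded below, most of the latter would have to be very long. We show that a very long region is a thin strip of a rigid shape, which must lean on a region of bounded size.

For the other two items we use the idea of \cite{PP,PPmin}: write the energy as an analytic function of variables in which the junctions are free to move, and apply a \L ojasiewicz inequality. The inequality of \cite{PP} does not apply directly, because along a sequence of shrinkers edges may collapse and regions may stretch to infinity. To handle collapse, we treat the direction of a short edge as an independent variable, as suggested by the degenerate regular networks of \cite{MNPS}. To handle long regions, we cut the network along a circle. A long region of angular width $\delta$ then acts on the inner part by a force that has a definite sign, and the largest of these forces is smaller than every power of the corresponding $\delta$. The \L ojasiewicz inequality forbids such forces, so the regions stay bounded. The same inequality then shows that energies cannot accumulate.

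\bigskip
\textbf{Organization.} Section~\ref{sec:Prelim} contains the definitions and the elementary properties of regions. In Section~\ref{sec:Finite} we describe long regions, Proposition~\ref{prop:Long}, and bound the number of regions, Theorem~\ref{thm:Count}. We then set up the \L ojasiewicz inequality, Proposition~\ref{prop:Loja}, and use it to prove Theorem~\ref{thm:Sequence}, which completes the proof of Theorem~\ref{thm:Main}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Networks and shrinkers}

We write $B_\rho$ for the open ball of radius $\rho$ centered at the origin, $|F|$ for the area of a set $F$, and $p\times q\eqdef p_1q_2-p_2q_1$. An oriented curve has unit tangent $\tau$, left unit normal $\nu$ and curvature vector $\boldsymbol k=k\nu$.

\begin{defn}[Networks]\label{def:Network}
A \emph{network} is a connected set $\Gamma\subset\R^2$ that is the union of finitely many smooth curves, its \emph{edges}, and has a finite set of \emph{junctions}. Each edge is either a compact arc joining two junctions, possibly equal, or a proper unbounded arc starting at a junction. Edges meet each other, or themselves, only at their endpoints. At each junction the unit tangents of the outgoing edges are distinct and form, up to a rotation, one of the sets
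\[
\{1,\omega^2,\omega^4\},\qquad \{1,\omega,\omega^3,\omega^4\},\qquad\{1,\omega,\dots,\omega^5\},\qquad\text{where }\omega=e^{i\pi/3}.
\]
The network is \emph{regular} if only the first case occurs. A single properly embedded curve without endpoints also counts as a regular network. A \emph{region} is a connected component of $\R^2\setminus\Gamma$.
\end{defn}

In all three cases the tangents at a junction sum to zero, and consecutive edges form an angle of $\frac\pi3$ or $\frac23\pi$.

\begin{defn}[Shrinkers]\label{def:Shrinker}
A \emph{shrinker} is a network whose edges satisfy $\boldsymbol k+p^\perp=0$, that is,
\begin{equation}\label{eq:Shrinker}
k=p\times\tau .
\end{equation}
\end{defn}

Equation \eqref{eq:Shrinker} is the geodesic equation of the analytic metric $g\eqdef e^{-|p|^2}g_{\rm eucl}$, and $\G$ is the $g$-length. The word \emph{geodesic} always refers to $g$. A shrinker without junctions is a line through the origin or the unit circle \cite{AL}, so from now on all shrinkers have at least one junction.

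Let $(r,\varphi)$ be polar coordinates, and let $\beta$ be the counterclockwise angle from $p$ to $\tau$. Along an edge parametrized by arclength, away from the origin,
\begin{equation}\label{eq:Polar}
r'=\cos\beta,\qquad \varphi'=\frac{\sin\beta}{r},\qquad \beta'=\Big(r-\frac1r\Big)\sin\beta .
\end{equation}
It follows that
\begin{equation}\label{eq:Clairaut}
c\eqdef e^{-|p|^2/2}\,p\times\tau=w(r)\sin\beta,\qquad\text{where } w(r)\eqdef re^{-r^2/2},
\end{equation}
is constant on each oriented edge. This is the first integral of \cite{AL}. It changes sign with the orientation. The function $w$ decreases to zero on $[1,+\infty)$, and $|c|\le w(r)$ at every point of the edge. If $c=0$, the edge lies on a line through the origin and we call it \emph{radial}. In particular every unbounded edge is a radial half-line.

\subsection{Regions}

\begin{defn}[Sides and corners]
The \emph{real sides} of a region $F$ are the oriented edges that have $F$ on their left. When the boundary is traversed with $F$ on the left, the tangent turns left by $\frac\pi3$ or $\frac23\pi$ at each junction. In the second case we insert a \emph{virtual side} of length zero, whose tangent is the sum of the incoming and outgoing tangents. The tangent then turns by exactly $\frac\pi3$ between any two consecutive sides, and we call each such turn a \emph{corner}. The constant $c$ of a virtual side is defined by \eqref{eq:Clairaut}. A side is \emph{positive} if $c>0$ and \emph{negative} if $c<0$.
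\end{defn}

Two virtual sides are never consecutive, and regular networks have none. Since $\Gamma$ is connected, a bounded region $F$ is an open disk and its sides form one closed walk, which need not be simple. We set $R(F)\eqdef\sup_{p\in F}|p|$.

The first lemma is the von Neumann--Mullins law for shrinkers.

\begin{lemma}\label{lem:Area}
A bounded region $F$ of a shrinker with $m$ sides has area $(6-m)\frac\pi6$. Hence $m\le5$ and $\frac\pi6\le|F|\le\pi$.
\end{lemma}

\begin{proof}
The boundary walk turns by $2\pi$ in total. By \eqref{eq:Shrinker} and Green's formula, $2\pi-m\frac\pi3=\oint k\de s=\oint p\times\tau\de s=2|F|$.
\end{proof}

A ray issuing from the origin is \emph{generic} if, away from the origin, it contains no junction and no point of a radial edge. All but finitely many rays are generic.

\begin{lemma}\label{lem:Potential}
For every shrinker $\Gamma$ there is a function $h$ on the set of regions which vanishes on the unbounded ones and satisfies
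\begin{equation}\label{eq:Potential}
c=h(\text{region on the left})-h(\text{region on the right})
\end{equation}
on every oriented edge. Moreover, the following hold.
\begin{enumerate}
\item Moving outwards along a generic ray, $h$ strictly decreases at each crossing of $\Gamma$. In particular $h>0$ on bounded regions.
\item An unbounded region has no positive side. An edge with unbounded regions on both sides is radial. Every junction other than the origin is a corner of a bounded region.
\item If $\Gamma$ has $E$ edges and $F$ is a bounded region with $R(F)>1$, then $h(F)\le E\,w(R(F))$.
\item An arc of an edge contained in $\overline B_\rho$ has length at most $2\rho+2\pi\rho^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants $c$ of the edges leaving a junction sum to zero, because the tangents do. As the plane is simply connected, \eqref{eq:Potential} defines $h$ up to an additive constant. A large circle crosses only half-lines, which have $c=0$. So $h$ has the same value on all unbounded regions, and we take this value to be zero.

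A generic ray crosses only nonradial edges, and does so transversally. If such an edge is oriented so that $c>0$, its left side faces the origin. Thus $h$ drops by $|c|$ at each crossing, which proves item 1. It also follows that a generic ray crosses each edge at most once.

By \eqref{eq:Potential} and $h\ge0$, a real side of an unbounded region has $c\le0$. The constant of a virtual side is the sum of those of the two adjacent sides, so the same is true for it. The second claim of item 2 follows from \eqref{eq:Potential}. At a junction other than the origin some edge is not radial, and this gives the third claim.

For item 3, follow a generic ray outwards from a point $p\in F$ with $|p|>1$. It crosses at most $E$ edges, each with $|c|\le w(|p|)$. Then let $|p|\to R(F)$.

Finally, along an edge we have $\langle p,\tau\rangle'=1-(p\times\tau)^2$. On a nonradial edge $(p\times\tau)^2\le r^3|\varphi'|$, and $\int|\varphi'|\de s\le2\pi$ because generic rays cross it at most once. Integrating gives item 4.
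\end{proof}

We also need the usual passage from local convexity to convexity.

\begin{lemma}\label{lem:Convex}
Let $F$ be a region of a shrinker, let $B$ be a small strongly convex ball of $g$, and let $D$ be a component of $F\cap B$. Then $D$ is geodesically convex. If $\partial D$ contains an arc of an edge, then $D$ lies on one side of the geodesic chord of $B$ extending that arc.
\end{lemma}

\begin{proof}
The boundary of $D$ consists of geodesic arcs and arcs of $\partial B$, and its angles seen from $D$ are less than $\pi$. A shortest path between two points of $D$, taken in the metric completion of $D$, therefore cannot bend at the boundary. It is a geodesic, and it stays in $D$, since it can neither pass through an angle nor be tangent to the boundary. Two points of $B$ are joined by only one geodesic in $B$, so $D$ is convex. If $D$ had points on both sides of the chord, we could join one of them to a point of $D$ close to the given arc, on the opposite side, by a geodesic crossing the arc. This contradicts convexity.
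\end{proof}

\section{Finiteness of shrinkers}\label{sec:Finite}

Both parts of the proof use the following description of a region that starts at bounded distance from the origin and extends very far.

\begin{prop}[Long regions]\label{prop:Long}
Let $F_j$ be a bounded region of a shrinker $\Gamma_j$, for $j\in\N$. Assume that $\dist(0,F_j)$ is bounded and $R(F_j)\to+\infty$. Then, after passing to a subsequence and rotating each $\Gamma_j$, there is $a\ge1$ such that the following hold.
\begin{enumerate}
\item For every sufficiently large $\rho$, the set $F_j\cap\partial B_\rho$ is a single arc for $j$ large, and $F_j\cap B_\rho$ converges to $[a,\rho]\times\{0\}$ in the Hausdorff distance.
\item Two consecutive sides of $F_j$ shrink to the point $(a,0)$, and their constants $c$ tend to $-\frac{\sqrt3}2w(a)$. For all other sides $c\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
We pass to subsequences without further mention. We may assume that $F_j$ has a fixed number of sides, and that each side and each corner either stays in a bounded set or has maximal distance from the origin tending to infinity. For sides of the second kind $c\to0$, by \eqref{eq:Clairaut}. Fix $\rho\ge3$ so large that $B_{\rho-2}$ meets every $F_j$ and contains all sides and corners of the first kind.

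\medskip
\emph{Step 1: the region is thin.} Fix $\rho'>\rho$. For $j$ large, the annulus $\{\rho-1\le r\le\rho'\}$ contains no corner of $F_j$, and $\sin\beta\to0$ uniformly on the part of $\partial F_j$ inside it. This part therefore consists of arcs that cross the annulus, along which the variation of $\varphi$ tends to zero.

Let $\alpha_j$ be any component of the nonempty set $F_j\cap\partial B_\rho$, and let $\delta_j$ be the angle it spans. The part of the annulus between the two arcs through the endpoints of $\alpha_j$ lies in $F_j$. Hence
\[
\tfrac12(\delta_j-o(1))(\rho'^2-\rho^2)\le|F_j|\le\pi .
\]
The same estimate shows that $\alpha_j$ is not the whole circle. Since $\rho'$ is arbitrary, $\delta_j\to0$. We rotate so that $\alpha_j$ converges to $(\rho,0)$.

Extend the two sides through the endpoints of $\alpha_j$ as geodesics. By continuous dependence on initial data, over any compact interval of the $x$-axis and for $j$ large they are graphs of functions $y_j^+$ and $y_j^-$. These tend to zero in $C^1_{\rm loc}(\R)$ and solve
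\[
y''=(1+y'^2)(xy'-y).
\]
We label them so that $u_j\eqdef y_j^+-y_j^-$ is positive at $x=\rho$. The boundary walk runs inwards along $y^+_j$ and outwards along $y_j^-$.

Let $x_j$ be the infimum of the numbers $x\in[-1,\rho]$ with the following property: over $[x,\rho]$ we have $u_j>0$, the two graphs lie in the interiors of the two sides, and the open strip between them lies in $F_j$. Then $x_j\le\rho-\frac12$ for $j$ large, and we may assume that $x_j\to a$. For each fixed $\rho'$ and $j$ large, $u_j>0$ on $(x_j,\rho']$.

\medskip
\emph{Step 2: the limit width.} The function $u_j$ solves a linear equation $u_j''=P_ju_j'+Q_ju_j$, with $P_j\to x$ and $Q_j\to-1$ locally uniformly. Hence $u_j/(|u_j(\rho)|+|u_j'(\rho)|)$ converges in $C^1_{\rm loc}(\R)$ to a function $U$ with
\[
U''-xU'+U=0,\qquad U\not\equiv0,\qquad U\ge0\ \text{ on }[a,+\infty).
\]
The quantity $W\eqdef e^{-x^2/2}(xU'-U)$ is constant, and $(U/x)'=We^{x^2/2}/x^2$ for $x>0$. Since $U$ is nonnegative near $+\infty$, we get
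\begin{equation}\label{eq:W}
W\ge0 .
\end{equation}
If $a<0$, then $U\ge0$ near $0$ and $U(0)=-W\le0$. This gives $U(0)=U'(0)=0$, which is impossible. So $a\ge0$, and in particular $x_j>-1$ for $j$ large.

\medskip
\emph{Step 3: the inner end.} Set $\zeta_j\eqdef u_j(x_j)$, which tends to zero. We have $\zeta_j>0$, because two distinct arcs of $\Gamma_j$ cannot meet at an angle smaller than $\frac\pi3$. Fix a small strongly convex ball $B$ centered at $(a,0)$. Let $D_j$ be the component of $F_j\cap B$ that contains the part of the strip immediately to the right of $x_j$. By Lemma~\ref{lem:Convex}, $D_j$ is convex and lies between the two graphs.

Consider the vertical segment joining the two graphs at $x=x_j$. By the definition of $x_j$, either one of its endpoints is a junction, or one of its interior points lies on $\Gamma_j$. In the first case the two real sides of $D_j$ at that junction have tangent lines meeting at an angle $\frac\pi3$. So one of them makes an angle of at least $\frac\pi6$ with the $x$-axis. In the second case $D_j$ contains a half-disk to the right of that point. The point is then not a junction, and the side through it has a vertical tangent there.

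In both cases Lemma~\ref{lem:Convex} shows that $D_j$ lies to the right of a geodesic which meets the segment and is uniformly transversal to the $x$-axis. Put $x_j'\eqdef x_j+\zeta_j$. Since $(y_j^\pm)'\to0$, it follows that
\[
D_j'\eqdef D_j\cap\{x<x_j'\}\quad\text{has diameter }O(\zeta_j),\qquad u_j(x_j')=(1+o(1))\zeta_j .
\]
Thus $D_j'$ is a Jordan domain, bounded by the vertical segment at $x_j'$ and by an arc $\gamma_j$ of the boundary walk of $F_j$. This arc goes from the upper graph to the lower one. Let $\kappa_j$ be the number of its corners. By \eqref{eq:Shrinker} and Green's formula,
\[
\int_{\gamma_j}k\de s=\int_{\gamma_j}p\times\tau\de s=2|D_j'|-x_j'u_j(x_j').
\]
The total turning of $\partial D'_j$ is $2\pi$, and therefore
\begin{equation}\label{eq:Robin}
\arctan(y_j^+)'(x_j')-\arctan(y_j^-)'(x_j')=(3-\kappa_j)\frac\pi3+x_j'u_j(x_j')-2|D_j'| .
\end{equation}
All terms except $(3-\kappa_j)\frac\pi3$ tend to zero, so $\kappa_j=3$ for $j$ large. As $|D_j'|=O(\zeta_j^2)$, equation \eqref{eq:Robin} now gives $u_j'(x_j')=(a+o(1))u_j(x_j')$, and hence $U'(a)=aU(a)$. Since $U\not\equiv0$, this forces $U(a)>0$. Then $W=e^{-a^2/2}(a^2-1)U(a)$, and \eqref{eq:W} yields $a\ge1$.

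\medskip
\emph{Step 4: conclusion.} We have shown that the boundary walk, after entering $B_\rho$ at one endpoint of $\alpha_j$, passes exactly three corners and leaves $B_\rho$ at the other endpoint. This holds along a subsequence for any choice of the components $\alpha_j$. Two different components would give six corners, against Lemma~\ref{lem:Area}. Hence $\alpha_j$ is the only component, and item 1 follows for this $\rho$. By Step 1 it holds for all larger radii too.

The two sides between the three corners shrink to $(a,0)$, and their directions tend to $\frac43\pi$ and $\frac53\pi$. So their constants tend to $-\frac{\sqrt3}2w(a)$. Every other side has a point outside $B_\rho$ and is therefore of the second kind. This proves item 2.
\end{proof}

\subsection{Bound on the number of regions}

We call a bounded region $F$ \emph{inner} if $\dist(0,F)\le1$, and \emph{outer} otherwise.

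\begin{lemma}\label{lem:Outer}
In every shrinker, the number of outer regions is at most five times the number of inner regions.
\end{lemma}

\begin{proof}
For a region $F$, let $\sigma(F)$ be the sum of $\sign c$ over its sides. Each edge occurs as a real side once with each orientation. At a junction of order four or six the angles of size $\frac\pi3$ come in opposite pairs, so the virtual sides there come in pairs with opposite tangents. Hence the sum of $\sigma$ over all regions is zero. By Lemma~\ref{lem:Potential}, $\sigma\le0$ on unbounded regions, and so
\[
\sum_{F\text{ bounded}}\sigma(F)\ge0 .
\]
Inner regions have $\sigma\le5$. It is enough to prove that an outer region $F$ has at least three negative sides, because then $\sigma(F)\le2-3=-1$.

The boundary walk of $F$ does not wind around the origin. So a real-valued determination of $\beta$ increases by $2\pi$ each time the walk is completed. At each corner $\beta$ increases by $\frac\pi3$. Along a side, $\beta$ either equals a fixed multiple of $\pi$ or stays strictly between two consecutive multiples of $\pi$.

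Repeat the walk periodically. The sides on which $\beta\in(\pi,2\pi)$ are consecutive, negative and distinct. Let $\ell$ be their number. The $\ell+1$ corners adjacent to them bring $\beta$ from a value at most $\pi$ to a value at least $2\pi$. Since $r>1$ on $\partial F$, equation \eqref{eq:Polar} shows that $\beta$ strictly decreases along each of these sides that is real. Hence $(\ell+1)\frac\pi3\ge\pi$, with strict inequality if one of the sides is real. Thus $\ell\ge2$. As two consecutive sides cannot both be virtual, the inequality is strict and $\ell\ge3$.
\end{proof}

\begin{teo}\label{thm:Count}
There is $N\in\N$ such that every shrinker has at most $N$ edges, $N$ junctions and $N$ regions.
\end{teo}

\begin{proof}
We claim that there is $R_1>0$ such that every bounded region $F$ of a shrinker with $F\not\subset B_{R_1}$ satisfies:
\begin{enumerate}
\item[(a)] if $\dist(0,F)\le2$, then $c<\frac12$ on all sides of $F$;
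\item[(b)] if $F$ is inner, then $c<-\frac12$ on some real side of $F$.
\end{enumerate}
Otherwise we could apply Proposition~\ref{prop:Long} to a sequence of counterexamples. Its second item contradicts the failure of (a). For inner regions its first item gives $a=1$. Since $\frac{\sqrt3}2w(1)=\frac{\sqrt3}{2\sqrt e}>\frac12$ and one of the two shrinking sides is real, the failure of (b) is contradicted as well.

By Lemma~\ref{lem:Area}, at most $6R_1^2$ regions of a shrinker lie in $B_{R_1}$. Let $F$ be an inner region not contained in $B_{R_1}$, and choose a side as in (b). With the opposite orientation, this edge is a side of a region $F'$ and has $c>\frac12$. By Lemma~\ref{lem:Potential}, $F'$ is bounded. The edge lies in $B_2$, because $w(2)<\frac12$. So (a) implies that $F'\subset B_{R_1}$.

We have associated with $F$, injectively, a side of a region contained in $B_{R_1}$. There are at most $30R_1^2$ such sides. Hence there are at most $36R_1^2$ inner regions and, by Lemma~\ref{lem:Outer}, at most $216R_1^2$ bounded regions. By Lemmas~\ref{lem:Area} and~\ref{lem:Potential} there are at most $5\cdot216R_1^2+1$ junctions. This bounds the number of edges, and then the number of unbounded regions.
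\end{proof}

\subsection{\L ojasiewicz inequality for \texorpdfstring{$\G$}{G}}

We use two classical results on real analytic functions, see \cite{Loj,BM}.

\begin{teo}[Gradient inequality and curve selection]\label{thm:Classical}
\leavevmode
\begin{enumerate}
\item If $f$ is analytic near $z_*\in\R^d$, there are $C>0$ and $\theta\in(0,\frac12]$ such that, for $z$ near $z_*$,
\begin{equation}\label{eq:Loja}
|f(z)-f(z_*)|^{1-\theta}\le C|\dd f(z)| .
\end{equation}
\item Let $S\subset\R^n$ be defined near a point $s\in\overline S\setminus S$ by finitely many analytic equations and inequalities. Then there is an analytic curve $\gamma$ with $\gamma(0)=s$ and $\gamma(t)\in S$ for small $t>0$.
\end{enumerate}
\end{teo}

The next proposition puts the energy of a truncated shrinker in a form to which \eqref{eq:Loja} applies, even if edges collapse or merge in the limit.

\begin{prop}\label{prop:Loja}
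Let $\rho>0$, and let $\Gamma_j$ be shrinkers that have no junction on $\partial B_\rho$ and cross $\partial B_\rho$ transversally at exactly $q\ge0$ points. For $i=1,\dots,q$, let $\alpha_{i,j}$ be the arcs into which these points divide $\partial B_\rho$, in cyclic order, and let $h_{i,j}$ be the value of $h$ on the region containing $\alpha_{i,j}$.

Then, along a subsequence, there are points $z_j\to z_*$ in some $\R^d$, a function $f$ analytic near $z_*$, and affine functions $\delta_1,\dots,\delta_q$ on $\R^d$ such that $\delta_i(z_j)$ is the angle spanned by $\alpha_{i,j}$ and
\begin{equation}\label{eq:Force}
f(z_j)=\G(\Gamma_j\cap B_\rho),\qquad \dd f(z_j)=-\sum_{i=1}^qh_{i,j}\,\dd\delta_i .
\end{equation}
In particular, there are $C>0$ and $\theta\in(0,\frac12]$ such that for $j$ large
\begin{equation}\label{eq:LojaG}
\big|\G(\Gamma_j\cap B_\rho)-f(z_*)\big|^{1-\theta}\le C\sum_{i=1}^qh_{i,j} .
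\end{equation}
\end{prop}

\begin{proof}
Choose $\varepsilon>0$ smaller than the injectivity radius of $g$ at all points of $B_{\rho+1}$. The map $(p,p')\mapsto\exp_p^{-1}(p')$ is analytic for $p\in B_{\rho+1}$ and $\dist_g(p,p')<\varepsilon$.

By Theorem~\ref{thm:Count} and item 4 of Lemma~\ref{lem:Potential}, $\Gamma_j\cap\overline B_\rho$ consists of a bounded number of arcs of bounded length. Subdivide them into a bounded number of pieces of positive $g$-length at most $\varepsilon/2$, and orient the pieces. Along a subsequence, all these subdivisions have the same underlying oriented graph and the same labeling of the nodes on $\partial B_\rho$.

The variable $z$ collects three kinds of data:
\begin{itemize}
\item a position $p_v\in\R^2$ for each interior node $v$;
\item an angle $\varphi_i$ for each of the $q$ boundary nodes, whose position is $\rho(\cos\varphi_i,\sin\varphi_i)$;
\item an auxiliary angle $\psi_e$ for each piece $e$.
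\end{itemize}
If $p_e^-$ and $p_e^+$ denote the positions of the initial and final nodes of $e$, we set
\[
f(z)\eqdef\sum_e e^{-|p_e^-|^2/2}\,\big\langle(\cos\psi_e,\sin\psi_e),\,\exp_{p_e^-}^{-1}(p_e^+)\big\rangle ,
\]
where the scalar product is Euclidean.

Let $z_j$ consist of the data of $\Gamma_j$, with $\psi_e\in[0,2\pi)$ the direction of the initial tangent of $e$. We take $\varphi_1\in[0,2\pi)$ and $\varphi_1<\dots<\varphi_q<\varphi_{q+1}\eqdef\varphi_1+2\pi$, so that $\alpha_{i,j}$ goes from $\varphi_i$ to $\varphi_{i+1}$. We set $\delta_i\eqdef\varphi_{i+1}-\varphi_i$. The sequence $z_j$ is bounded, so a subsequence converges to some $z_*$. The function $f$ is analytic near $z_*$, also when $p_e^-=p_e^+$ at $z_*$ for some $e$.

Let $\lambda(z)\eqdef\sum_e\dist_g(p_e^-,p_e^+)$. By the Cauchy--Schwarz inequality $f\le\lambda$, and $f(z_j)=\lambda(z_j)=\G(\Gamma_j\cap B_\rho)$. All pieces of $\Gamma_j$ have positive length, so $\lambda$ is smooth near $z_j$. Hence $\dd f(z_j)=\dd\lambda(z_j)$.

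In the first variation of $\lambda$ the interior nodes give no contribution, because the tangents there sum to zero. The $i$-th boundary node contributes $c_i\,\dd\varphi_i$, where $c_i$ is the constant \eqref{eq:Clairaut} of the edge through it, oriented outwards. By \eqref{eq:Potential}, $c_i=h_{i,j}-h_{i-1,j}$, with indices modulo $q$. Therefore
\[
\dd f(z_j)=\sum_i(h_{i,j}-h_{i-1,j})\,\dd\varphi_i=-\sum_ih_{i,j}\,\dd\delta_i .
\]
This is \eqref{eq:Force}, and \eqref{eq:LojaG} follows from \eqref{eq:Loja}.
\end{proof}

We now show that the coefficients in \eqref{eq:Force} cannot be positive and extremely small.

\begin{lemma}\label{lem:NoFlat}
Let $L\ge1$, and let $f,\delta_1,\dots,\delta_L$ be analytic near $z_*\in\R^d$, with $\delta_i(z_*)=0$ for all $i$. Then there is $K\in\N$ such that, for $z$ close enough to $z_*$, the system
\begin{equation}\label{eq:System}
\dd f(z)=-\sum_{i=1}^Lh_i\,\dd\delta_i(z),\qquad \delta_i(z)>0,\qquad 0<h_i\le h_1\le\delta_1(z)^K\qquad(i=1,\dots,L)
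\end{equation}
has no solution $(h_1,\dots,h_L)$.
\end{lemma}

\begin{proof}
Let $\theta$ be as in \eqref{eq:Loja} and take $K>1/\theta$. If the claim fails, then $(z_*,0)$ lies in the closure of the set of solutions $(z,h)$ of \eqref{eq:System}. By Theorem~\ref{thm:Classical} there is an analytic curve $(z(t),h(t))$ that starts at $(z_*,0)$ and solves \eqref{eq:System} for small $t>0$. Let $m\ge1$ and $n\ge1$ be the orders of vanishing of $h_1(t)$ and $\delta_1(z(t))$ at $t=0$. Then $m\ge Kn$.

Each function $\delta_i(z(t))$ is analytic, vanishes at $0$ and is positive for small $t>0$. So its derivative is positive for small $t>0$. Hence there is no cancellation in the sum
\[
-\frac{\dd}{\dd t}f(z(t))=\sum_ih_i(t)\,\frac{\dd}{\dd t}\delta_i(z(t))\ge h_1(t)\,\frac{\dd}{\dd t}\delta_1(z(t)),
\]
and we get $|f(z(t))-f(z_*)|\ge C^{-1}t^{m+n}$. On the other hand $|\dd f(z(t))|\le Ch_1(t)\le C't^m$. Inequality \eqref{eq:Loja} now implies $(1-\theta)(m+n)\ge m$. Thus $n\ge\theta m\ge\theta Kn>n$, a contradiction.
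\end{proof}

\subsection{Confinement of regions and finiteness of energies}

The remaining items of Theorem~\ref{thm:Main} follow from the next statement about sequences.

\begin{teo}\label{thm:Sequence}
Every sequence of shrinkers has a subsequence $\Gamma_j$ with the following properties: there is $\rho>0$ such that each $\Gamma_j\setminus B_\rho$ is a union of radial half-lines, and $\G(\Gamma_j)$ does not depend on $j$.
\end{teo}

\begin{proof}
By Theorem~\ref{thm:Count} we may assume that the numbers of edges, junctions and bounded regions are constant, and we label these objects. We may also assume that each of them either stays in a bounded set or has supremum of $|p|$ tending to infinity, and that each bounded region $F_j$ is of one of three kinds:
\begin{itemize}
\item \emph{tame}, if $R(F_j)$ is bounded;
\item \emph{long}, if $\dist(0,F_j)$ is bounded and $R(F_j)\to+\infty$;
\item \emph{far}, if $\dist(0,F_j)\to+\infty$.
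\end{itemize}
After passing to a further subsequence, Proposition~\ref{prop:Long} applies to each long region, with its own rotation. Fix $\rho>1$ so large that its first item holds for all of them, and that $B_{\rho-1}$ contains all the edges, junctions and regions that stay bounded.

For $j$ large there is no junction on $\partial B_\rho$. The edges that meet $\partial B_\rho$ have $c\to0$, so they cross it transversally. Each arc of $\partial B_\rho\setminus\Gamma_j$ lies in a long or in an unbounded region. A point of $\Gamma_j\cap\partial B_\rho$ is either one of the two endpoints of the arc of a long region, or lies on a radial edge, by item 2 of Lemma~\ref{lem:Potential}. So the number $q$ of these points is bounded, and we may assume that it is constant. We apply Proposition~\ref{prop:Loja}.

A generic ray through a far region meets $\partial B_\rho$ in a region with a larger value of $h$. That region is bounded, and hence long. Consequently,
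\begin{equation}\label{eq:Far}
\text{for every far region there is a long region with a larger value of }h.
\end{equation}

\medskip
\emph{Step 1: there are no long regions.} Suppose that there are $L\ge1$ of them. Renumber the arcs so that $\alpha_{1,j},\dots,\alpha_{L,j}$ are those of the long regions and, along a subsequence, $h_{1,j}$ is the largest of $h_{1,j},\dots,h_{L,j}$. The other arcs have $h_{i,j}=0$. For $i\le L$ we have $h_{i,j}>0$ and $\delta_i(z_j)>0$, while $\delta_i(z_*)=0$ by Proposition~\ref{prop:Long}.

Let $F_j$ be the region containing $\alpha_{1,j}$, and put $R_j\eqdef R(F_j)$. By \eqref{eq:Far}, $F_j$ maximizes $h$ among all regions that are not tame. A real side of $F_j$ with a point outside $B_\rho$ cannot have a tame region on its right. So it has $c\ge0$, by \eqref{eq:Potential}. Hence the polar angle is nondecreasing along the part of the boundary walk of $F_j$ that lies outside $B_\rho$.

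By Proposition~\ref{prop:Long}, the part of the walk inside $B_\rho$ stays close to a radial segment at distance at least $1$ from the origin. Along it the polar angle changes by $-\delta_1(z_j)$. The whole walk does not wind around the origin, so along the outer part the angle increases by exactly $\delta_1(z_j)$. It follows that $F_j\setminus B_\rho$ lies in a circular sector of opening $\delta_1(z_j)$ and radius $R_j$. Since $|F_j\cap B_\rho|\to0$, Lemma~\ref{lem:Area} gives
\[
\frac\pi6\le|F_j|\le o(1)+\frac12\,\delta_1(z_j)R_j^2 .
\]
Thus $\delta_1(z_j)\ge R_j^{-2}$ for $j$ large. By item 3 of Lemma~\ref{lem:Potential}, for every fixed $K$ and all large $j$,
\[
h_{1,j}\le NR_je^{-R_j^2/2}\le R_j^{-2K}\le\delta_1(z_j)^K .
\]
Together with \eqref{eq:Force}, this shows that $z_j$ and $(h_{1,j},\dots,h_{L,j})$ solve \eqref{eq:System}. This contradicts Lemma~\ref{lem:NoFlat}.

\medskip
\emph{Step 2: conclusion.} By Step 1 and \eqref{eq:Far}, all bounded regions are tame and hence lie in $B_{\rho-1}$. By item 2 of Lemma~\ref{lem:Potential}, all junctions lie in $\overline B_{\rho-1}$, and every edge with a point outside $B_\rho$ is radial. Such an edge cannot be a segment between two junctions, so it is a half-line. Therefore $\Gamma_j\setminus B_\rho$ consists of $q$ radial half-lines, and all the numbers $h_{i,j}$ vanish. Inequality \eqref{eq:LojaG} then gives, for $j$ large,
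\[
\G(\Gamma_j)=f(z_*)+q\int_\rho^{+\infty}e^{-r^2/2}\de r ,
\]
which does not depend on $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Lines and the unit circle satisfy the three statements, so we only consider shrinkers with junctions. Item 1 is Theorem~\ref{thm:Count}. If item 2 failed, there would be shrinkers $\Gamma_j$ such that $\Gamma_j\setminus B_j$ is not a union of radial half-lines. If item 3 failed, there would be a sequence of shrinkers with pairwise distinct energies. Both are excluded by Theorem~\ref{thm:Sequence}.
\end{proof}

\end{document}
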